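\documentclass[oneside,12pt]{amsart}
\usepackage{amssymb,amsmath,mathrsfs}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{maintheorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\shE}{\mathscr{E}}
\newcommand{\shO}{\mathscr{O}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Sing}{\operatorname{Sing}}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\Image}{\operatorname{Im}}
\newcommand{\gr}{\operatorname{gr}}

\begin{document}

\title[Algebraization over imperfect fields]{Algebraization of isolated singularities and formal varieties over imperfect fields}
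\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In characteristic $p>0$, every complete noetherian local ring with an isolated singularity is the completion of a local ring on a scheme of finite type over the residue field, with no assumption on that field. More generally, affine formal varieties that are regular off the closed fiber are algebraizable, together with strict normal crossing divisors. This answers a question of Temkin in equal characteristic. The statement fails for a prescribed field of representatives, and the proof consists in moving that field into general position, where regularity and smoothness agree.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

A complete local ring is given by power series, and in general these cannot be replaced by polynomials: as Whitney observed \cite{Whitney}, the type of a singularity may vary along a curve in a transcendental way. Isolated singularities behave better. Extending a result of Samuel on hypersurfaces \cite{Samuel}, Artin proved that an equidimensional quotient of $k[[x_1,\ldots,x_n]]$ is algebraic if its punctured spectrum is \emph{smooth over $k$}, in the sense of the Jacobian criterion (\cite{Artin}, Theorem 3.8). Elkik obtained the analogous result for affine formal schemes of finite type over $k[[\pi]]$ with smooth generic fiber (\cite{Elkik}, Th\'eor\`eme 7), and \cite{SP} contains generalizations to other base rings, always under a smoothness assumption.

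The intrinsic condition, however, is \emph{regularity}. It is weaker than smoothness when the ground field is imperfect, and in characteristic $p>0$ such fields appear as soon as one localizes at a non-closed point. Temkin \cite{Temkin 2008} used Elkik's Theorem to deduce resolution of singularities for quasi-excellent schemes of characteristic zero from the case of varieties, and asked in Section 3.3 of that paper for local algebraization under a mere regularity assumption. In his survey \cite{Temkin 2011} he explains that the gap between regular and smooth confines the algebraization step to characteristic zero, and he also raises the problem of algebraizing pairs.

We solve both problems in characteristic $p>0$. The ideal of definition need not be principal, no shrinking is necessary, and the field may have infinite $p$-degree:

\begin{maintheorem}
(see Thm.\ \ref{algebraization})
Let $A$ be a noetherian $\FF_p$-algebra that is complete with respect to an ideal $I$, with $A/I$ of finite type over a field $k$. Suppose $\Spec(A)\smallsetminus V(I)$ is regular. Then $A$ is the completion of a $k$-algebra $C$ of finite type along an ideal $\fc$ with $I=\fc A$, and one may arrange that $\Spec(C)\smallsetminus V(\fc)$ is smooth.
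\end{maintheorem}

A closed subscheme that is regular outside $V(I)$, or a divisor that has strict normal crossings there, can be algebraized at the same time. Taking for $I$ a maximal ideal, one sees that \emph{all isolated singularities of characteristic $p$ are algebraic}, and in particular all normal surface singularities.

No $k$-algebra structure on $A$ is given in advance, and this is essential. Over every imperfect field we construct an isolated hypersurface singularity that is not algebraic as a $k$-algebra (Theorem \ref{examples}). So the proof has to select a suitable field of representatives. This is achieved by our second main result, which allows arbitrary singularities:

\begin{maintheorem}
(see Thm.\ \ref{representatives} and Cor.\ \ref{geometrically normal})
Each complete noetherian local $\FF_p$-algebra $A$ has a field of representatives over which all regular localizations $A_\fp$ are geometrically regular. If $A$ is normal, it is geometrically normal over this field.
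\end{maintheorem}

For the minimal primes of a reduced equidimensional ring, this is contained in Gabber's refinement of Cohen's Structure Theorem (\cite{ILO}, Expos\'e IV), which is likewise proved by changing the lift of a $p$-basis. The new point is that a single field serves on the entire regular locus.

Algebraization allows Temkin's argument to run in characteristic $p$. Thus Grothendieck's resolution problem for quasi-excellent $\FF_p$-schemes (\cite{EGA}, 7.9.6) reduces to non-embedded desingularization of varieties, with no increase in dimension (Theorem \ref{desingularization}). This application is a reduction only. Its conclusion is known up to dimension three by work of Cossart and Piltant \cite{CP}, with proper morphisms in place of blowing-ups. Perry and Schreieder \cite{PS} recently sketched a proof of resolution over perfect fields of large characteristic, and report on an anonymous formalized proof in all positive characteristics. We do not use these results, and do not claim that they provide desingularizations in the form required here. Mixed characteristic is not treated in this paper.

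Let us describe the method. Write $A$ as a quotient of a power series ring. By a theorem of Nagata, regularity is detected by a Jacobian matrix, provided one also differentiates with respect to a $p$-basis of $k$, and finitely many members $t_1,\ldots,t_r$ suffice. Replacing $t_i$ by $t_i+u_i$ gives a new field of representatives. Smoothness over the new field holds wherever the differentials $d(t_i+u_i)$ are independent in a certain vector bundle. The rank of this bundle exceeds the dimension of its base by more than $r$, so a general position argument makes them independent everywhere. This argument is modeled on the theory of basic elements of Eisenbud and Evans \cite{EE}; basic elements were applied to differentials by Flenner in his local Bertini Theorems \cite{Flenner}. Afterwards we follow Artin's idea \cite{Artin} of approximating the equations together with their relations, and remove the error by successive coordinate changes.

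\medskip
The paper has the following structure. Section \ref{Generalities} recalls what we need on derivations of power series rings, and Section \ref{Statement} gives the precise results. The general position argument occupies Section \ref{General position}, and is applied to fields of representatives in Section \ref{Moving}. Section \ref{Determinacy} establishes finite determinacy for families of ideals. The non-algebraic examples are constructed in Section \ref{Examples}. The remaining proofs are assembled in Section \ref{Proofs}.

\section{Generalities on power series and derivations}
\label{Generalities}

Throughout, $k$ is a field of characteristic $p>0$. We work with the ring
$$
P=k[y_1,\ldots,y_{n'}][[x_1,\ldots,x_{n''}]],\qquad \fa=(x_1,\ldots,x_{n''}),
$$
and the open set $U=\Spec(P)\smallsetminus V(\fa)$. When the distinction between the two kinds of variables plays no role, we list them as $z_1,\ldots,z_n$. The ring $P$ is the completion of $k[z]$ along the ideal generated by the $x_i$. It is regular of dimension $n$, all its maximal ideals contain $\fa$, and it is excellent by a theorem of Valabrega \cite{Valabrega}.

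A ring endomorphism of $P$ that is congruent to the identity modulo $\fa^2$ induces the identity on $\gr_\fa(P)$. It is therefore an automorphism, and preserves $\fa$ and $U$.

Fix a $p$-basis $B\subset k$. The differentials of the elements of $B\cup\{z_1,\ldots,z_n\}$ form a basis of $\Omega^1_{k[z]/\FF_p}$. Every derivation $D$ satisfies $D(\fa^{l+1})\subset \fa^l$, so the dual derivations extend to derivations
$$
\partial_b:P\longrightarrow P,\qquad b\in B\cup\{z_1,\ldots,z_n\}.
$$
For the same reason, a derivation $P\to P$ that vanishes on $B$ and on the $z_j$ is zero.

Let $\fp\subset P$ be a prime ideal and $g_1,\ldots,g_c\in\fp$. If there are derivations with $\det(D_ig_j)\notin\fp$, then the $g_j$ are linearly independent in $\fp P_\fp/\fp^2P_\fp$, hence part of a regular system of parameters for $P_\fp$. The converse is a form of Nagata's Jacobian Criterion:

\begin{proposition}
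\label{nagata}
Suppose $g_1,\ldots,g_c\in P$ are part of a regular system of parameters for $P_\fp$. Then the matrix $(\partial_bg_j)$, with $b\in B\cup\{z_1,\ldots,z_n\}$, has rank $c$ over $\kappa(\fp)$.
\end{proposition}

\begin{proof}
After adding further elements, we may assume that the $g_j$ form a full regular system of parameters. Let $R$ be the completion of $P$ at a maximal ideal containing $\fp$, and $\fq\subset R$ be a prime that is minimal over $\fp R$. Then $\fq\cap P=\fp$. The ring $R/\fp R$ is reduced because $P$ is excellent, so the $g_j$ form a regular system of parameters for $R_\fq$. Since $R$ is a power series ring over a field, Nagata's Theorem (\cite{Matsumura}, Theorem 30.10) gives elements $f_1,\ldots,f_c\in\fq$ and derivations $D_1,\ldots,D_c$ of $R$ with $\det(D_if_j)\notin\fq$. Expressing the $f_j$ through the $g_j$ in $R_\fq$, we get $\det(D_ig_j)\notin\fq$.

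Let $\fd\subset P$ be the ideal generated by the $c$-minors of $(\partial_bg_j)$. Given $l\geq 1$, write each $g_j$ as the sum of a polynomial and an element of $\fa^{l+1}$. Applying the chain rule to the polynomials, we obtain a finite set $S$ of indices with
$$
D_ig_j\equiv\sum_{b\in S}D_i(b)\,\partial_bg_j\pmod{\fa^lR}.
$$
The Cauchy--Binet Formula shows $\det(D_ig_j)\in\fd R+\fa^lR$. This holds for all $l$, so the determinant lies in $\fd R$ by Krull's Intersection Theorem. Consequently $\fd\not\subset\fp$.
\end{proof}

Let $J\subset \fp$ be an ideal. We say that $P/J$ is \emph{smooth at $\fp$} if $JP_\fp$ is generated by elements $g_1,\ldots,g_c$ for which the smaller matrix $(\partial_{z_i}g_j)$ has rank $c$ over $\kappa(\fp)$. The same then holds for every minimal system of generators of $JP_\fp$. For a finite extension $k\subset k'$, the ring $P\otimes_kk'$ is the corresponding power series ring over $k'$, and the rank condition persists. So smoothness at $\fp$ implies that $(P/J)_\fp$ is geometrically regular over $k$.

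As Cohen showed \cite{Cohen}, fields of representatives correspond to lifts of a $p$-basis. We use this in the following form:

\begin{lemma}
\label{automorphism}
Let $t_1,\ldots,t_r\in B$ be distinct, and $u_1,\ldots,u_r\in\fa^N$ for some $N\geq 2$. Then there is a ring automorphism $\sigma$ of $P$, congruent to the identity modulo $\fa^N$, that satisfies $\sigma(t_i)=t_i+u_i$ and fixes the $z_j$ and the remaining elements of $B$.
\end{lemma}

\begin{proof}
The set $B$ is algebraically independent over $\FF_p$, and $k$ is formally \'etale over $\FF_p[B]$, see \cite{Matsumura}, \S26. So for each $l\geq N$ the canonical map $k\to P/\fa^N$ has a unique lift to $P/\fa^l$ with the prescribed values on $B$. In the limit we get $k\to P$. Extend this to $k[z]$ by fixing the variables, and then to $P$ by continuity. The resulting endomorphism is congruent to the identity modulo $\fa^N$, hence bijective.
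\end{proof}

\section{Statement of the main results}
\label{Statement}

An \emph{adic pair over $k$} consists of a noetherian $\FF_p$-algebra $A$, an ideal $I$ for which $A$ is separated and complete, and the structure of a $k$-algebra of finite type on $A/I$. The formal spectra of such rings are the affine formal varieties of characteristic $p$, called special formal schemes in \cite{Temkin 2008}. They are termed \emph{rig-regular} if $\Spec(A)\smallsetminus V(I)$ is regular.

A \emph{field of representatives} is a ring homomorphism $k\to A$ that lifts $k\to A/I$. It exists because $k$ is formally smooth over $\FF_p$. Each field of representatives extends, for suitable $n'$ and $n''$, to a surjection
$$
\pi:P\longrightarrow A\qquad\text{with}\qquad \pi(\fa)=I.
$$
Indeed, send the $y_i$ to lifts of algebra generators of $A/I$, and the $x_i$ to generators of $I$. We call $\pi$ a \emph{presentation}.

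Ideals $\fb_1,\ldots,\fb_m$ in a noetherian ring $A$ are said to be in \emph{coordinate position} at a prime $\fp$ if $A_\fp$ is regular, and has a regular system of parameters such that each $\fb_iA_\fp$ is either the unit ideal or generated by a subset of these parameters. For $m=0$ this just means that $A_\fp$ is regular. Further examples are the ideal of a regular subscheme in a regular scheme, or the ideals of the components of a strict normal crossing divisor.

\begin{theorem}
\label{algebraization}
Let $(A,I)$ be an adic pair over $k$, and $\fb_1,\ldots,\fb_m$, $m\geq 0$ be ideals that are in coordinate position at every prime not containing $I$. Then there is a $k$-algebra $C$ of finite type with ideals $\fc,\fc_1,\ldots,\fc_m$, and a ring isomorphism $\widehat{C}\to A$ from the $\fc$-adic completion, such that the following holds:
\begin{enumerate}
\item We have $\fc A=I$ and $\fc_iA=\fb_i$, and the map $C/\fc\to A/I$ is $k$-linear.
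\item Outside $V(\fc)$, the scheme $\Spec(C)$ and all scheme-theoretic intersections of the $V(\fc_i)$ are smooth over $k$.
\end{enumerate}
\end{theorem}

The case where $I$ is maximal and $m=0$ reads as follows:

\begin{corollary}
\label{isolated}
Let $A$ be a complete noetherian local $\FF_p$-algebra whose punctured spectrum is regular, and $k$ be its residue field. Then $A\simeq\widehat{\shO}_{X,a}$ for some $k$-scheme $X$ of finite type and some rational point $a\in X$ whose complement is smooth.
\end{corollary}

The next result makes no assumption on the singularities:

\begin{theorem}
\label{representatives}
Let $(A,I)$ be an adic pair over $k$, and $\fb_1,\ldots,\fb_m$ be arbitrary ideals. For each field of representatives $\iota_0$ and each $N\geq 2$, there is a field of representatives $\iota\equiv\iota_0$ modulo $I^N$ with the following property: whenever $\fp\supset\fb_i$ is a prime that does not contain $I$ and $(A/\fb_i)_\fp$ is regular, this local ring is geometrically regular over $\iota(k)$.
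\end{theorem}

\begin{corollary}
\label{geometrically normal}
Each complete noetherian local $\FF_p$-algebra $A$ has a field of representatives $k\subset A$ over which all regular localizations $A_\fp$ are geometrically regular. If $A$ is reduced, or normal, or satisfies Serre's Condition $(R_j)$, then the same holds for $A\otimes_kk'$, for every finite extension $k\subset k'$.
\end{corollary}

In Theorem \ref{algebraization} and Corollary \ref{isolated} one cannot prescribe the field of representatives:

\begin{theorem}
\label{examples}
Suppose $k$ is imperfect. Then there are $k$-algebras
$$
A_1=k[[x,y,z,w]]/(f_1)\qquad\text{and}\qquad A_2=k[x,y,w][[z]]/(f_2),
$$
the first with regular punctured spectrum and the second regular, neither of which is $k$-isomorphic to the completion of a $k$-algebra of finite type along an ideal.
\end{theorem}

Following \cite{Temkin 2008}, a \emph{desingularization} of a reduced noetherian scheme $X$ is a blowing-up $X'\to X$, with center supported in $\Sing(X)$, such that $X'$ is regular.

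\begin{theorem}
\label{desingularization}
Fix a prime $p$ and some $0\leq d\leq\infty$. Suppose all reduced quasiprojective schemes of dimension at most $d$ over fields of characteristic $p$ admit desingularizations. Then so do all reduced noetherian quasi-excellent $\FF_p$-schemes of dimension at most $d$.
\end{theorem}

Theorem \ref{examples} is proved in Section \ref{Examples}, and the other results in Section \ref{Proofs}.

\section{Sections in general position}
\label{General position}

We need nowhere vanishing sections of vector bundles, subject to the constraint that they are exact differentials. So only constants may be used as coefficients. Our schemes are not of finite type over the field of constants, and we replace the usual dimension count by the induction of Eisenbud and Evans \cite{EE}.

For a point $w$ in a noetherian scheme $W$, write $\delta(w)$ for the dimension of its closure in $W$.

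\begin{lemma}
\label{general section}
Let $F$ be an infinite field, $W$ a noetherian $F$-scheme, and $\shE$ a locally free sheaf of finite rank, whose rank at each $w\in W$ is greater than $\delta(w)$. Let $e_0,\ldots,e_s$ be global sections that generate $\shE$. Then there are $\lambda_1,\ldots,\lambda_s\in F$ such that $e_0+\sum\lambda_je_j$ vanishes nowhere.
\end{lemma}

\begin{proof}
Write $\rho(w)$ for the dimension of the span of $e_0,\ldots,e_s$ in $\shE\otimes\kappa(w)$. We prove the assertion by induction on $s$, replacing the assumption that the sections generate by the weaker condition
\begin{equation}
\label{rank condition}
\rho(w)\geq\min(s+1,\,\delta(w)+1)\qquad\text{for all $w\in W$}.
\end{equation}
For $s=0$ this says that $e_0$ vanishes nowhere. Now suppose $s\geq 1$.

Call a point \emph{critical} if $\rho(w)=\delta(w)+1\leq s$. Let $w$ be critical, and set $l=\rho(w)$. Every proper generization $w'$ has $\delta(w')\geq l$, and thus $\rho(w')\geq l+1$ by \eqref{rank condition}. So $w$ is a generic point of the closed set where $\rho\leq l$. It follows that there are only finitely many critical points.

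Given $\lambda=(\lambda_0,\ldots,\lambda_{s-1})\in F^s$, consider the $s$ sections $e'_j=e_j+\lambda_je_s$, $0\leq j\leq s-1$, with rank function $\rho'\geq\rho-1$. At a point that is not critical, we have $\rho(w)=s+1$ or $\rho(w)\geq\delta(w)+2$. Hence $\rho'(w)\geq\min(s,\delta(w)+1)$, whatever $\lambda$ is.

At a critical point $w$, choose a non-trivial relation $\sum_{j=0}^s\mu_je_j=0$ in $\shE\otimes\kappa(w)$. Then
$$
\sum_{j<s}\mu_je_j'=\Bigl(\sum_{j<s}\mu_j\lambda_j-\mu_s\Bigr)e_s.
$$
If the scalar on the right is non-zero, $e_s$ lies in the span of the $e'_j$, and $\rho'(w)=\rho(w)=\delta(w)+1$. The $\lambda\in F^s$ for which the scalar vanishes form a proper affine subspace, possibly empty. Since $F$ is infinite, some $\lambda$ avoids these finitely many subspaces. Then $e'_0,\ldots,e'_{s-1}$ satisfy \eqref{rank condition} with $s-1$ in place of $s$. The section provided by the induction hypothesis has the required form.
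\end{proof}

\section{Moving the field of representatives}
\label{Moving}

We now show that an automorphism of the ring $P$ converts regularity into smoothness.

\begin{proposition}
\label{moving}
Let $J_1,\ldots,J_m\subset P$ be ideals, and $N\geq 2$. Then there is a ring automorphism $\sigma$ of $P$, congruent to the identity modulo $\fa^N$, such that each $P/\sigma^{-1}(J_\nu)$ is smooth at all points of $U$ at which it is regular.
\end{proposition}

\begin{proof}
If $k$ is perfect then $B$ is empty, and the identity works by Proposition \ref{nagata}. So assume that $k$ is imperfect. Then $F=k^p$ is infinite.

Let $W_\nu$ be the regular locus of the scheme $U\cap\Spec(P/J_\nu)$, which is open in that scheme. Given $\fp\in W_\nu$, choose $g_1,\ldots,g_c\in J_\nu$ that generate $J_\nu P_\fp$ and are part of a regular system of parameters. By Proposition \ref{nagata}, some $c$-minor of $(\partial_bg_j)$ is non-zero at $\fp$. On a neighborhood of $\fp$ the minor remains non-zero, and the $g_j$ generate $J_\nu$. Finitely many such neighborhoods cover the $W_\nu$. Let $t_1,\ldots,t_r$ be the elements of $B$ that occur in the corresponding minors. Write
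$$
(v_1,\ldots,v_{n+r})=(z_1,\ldots,z_n,t_1,\ldots,t_r),
$$
and consider the $F$-linear derivation
$$
d:P\longrightarrow P^{n+r},\qquad df=(\partial_{v_1}f,\ldots,\partial_{v_{n+r}}f).
$$
Let $W$ be the disjoint union of the $W_\nu$, and $\shE_0$ be the sheaf on $W$ whose restriction to $W_\nu$ is the quotient of $\shO_{W_\nu}^{n+r}$ by the subsheaf generated by $d(J_\nu)$. On each of the above neighborhoods, this subsheaf is generated by $dg_1,\ldots,dg_c$, and these are independent in every fiber. So $\shE_0$ is locally free, of rank $n+r-c$ there.

A prime $\fp\in W_\nu$ in such a neighborhood has height at least $c$. Every chain of primes in $U$ can be prolonged by a maximal ideal, because the maximal ideals of $P$ lie outside $U$. This gives
\begin{equation}
\label{dimension bound}
\delta(\fp)\leq n-c-1.
\end{equation}

Choose a power $q\geq N$ of $p$. The elements $x_i^qv_l$ lie in $\fa^N$, and their differentials $x_i^q\,dv_l$ generate $\shO_U^{n+r}$. We now construct $u_1,\ldots,u_r\in\fa^N$ and locally free quotients $\shE_1,\ldots,\shE_r$ of $\shE_0$, with $\shE_i$ of rank $n+r-c-i$. Suppose $\shE_{i-1}$ is given, for some $1\leq i\leq r$. By \eqref{dimension bound} its rank is everywhere greater than $\delta$. Apply Lemma \ref{general section} with $e_0=dt_i$, and with the differentials of the $x_j^qv_l$ as the other sections. Since $d$ is $F$-linear, we obtain some $u_i\in\fa^N$ such that $d(t_i+u_i)$ vanishes nowhere as a section of $\shE_{i-1}$. Let $\shE_i$ be the quotient by this section.

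Put $t'_i=t_i+u_i$. By construction, at each $\fp\in W_\nu$ the vectors
\begin{equation}
\label{independent}
dg_1,\ldots,dg_c,\ dt'_1,\ldots,dt'_r\in\kappa(\fp)^{n+r}
\end{equation}
are linearly independent. Let $\sigma$ be the automorphism from Lemma \ref{automorphism}, and set $v'_l=\sigma(v_l)$ and $\partial'_l=\sigma\circ\partial_{v_l}\circ\sigma^{-1}$. Every derivation $D$ of $P$ that vanishes on $B\smallsetminus\{t_1,\ldots,t_r\}$ equals $\sum D(v_l)\partial_{v_l}$, because the difference vanishes on $B$ and on the variables. Applying this to $\sigma^{-1}\circ D\circ\sigma$ gives $D=\sum D(v'_l)\partial'_l$. Taking for $D$ the components of $d$, we arrive at
$$
df=\sum_{l=1}^n\partial'_l(f)\,dz_l+\sum_{i=1}^r\partial'_{n+i}(f)\,dt'_i.
$$
So a non-trivial linear relation over $\kappa(\fp)$ among the $c$ vectors $(\partial'_1g_j,\ldots,\partial'_ng_j)$ would yield one among the vectors \eqref{independent}. Hence the matrix $(\partial'_lg_j)_{l\leq n}$ has rank $c$ at $\fp$. Applying $\sigma^{-1}$, we see that $(\partial_{z_l}\sigma^{-1}(g_j))$ has rank $c$ at $\sigma^{-1}(\fp)$. In other words, $P/\sigma^{-1}(J_\nu)$ is smooth at $\sigma^{-1}(\fp)$. These primes are exactly its regular points in $U$.
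\end{proof}

\section{Finite determinacy for families of ideals}
\label{Determinacy}

In this section all automorphisms are $k$-linear. We show that certain families of ideals do not change, up to automorphisms, if generators and relations are perturbed simultaneously. For a single ideal in $k[[x_1,\ldots,x_n]]$ such results are classical, compare \cite{Samuel}, \cite{Artin} and \cite{CS}. We give a direct proof in the generality we need.

Let $J_0,\ldots,J_m\subset P$ be ideals. Choose generators for each, and stack them into a column vector $g\in P^s$ with $m+1$ blocks. For $i\leq j$, call a matrix with $s$ columns \emph{of type $(i,j)$} if its columns outside the $i$-th and $j$-th block are zero. Choose a matrix $R_{ij}$ of type $(i,j)$ whose rows generate the module of relations among the entries of $g$ in these blocks. Write $s_{ij}$ for its number of rows.

Let $\Theta=\bigoplus P\,\partial_{z_l}$, and let $\mathfrak{M}$ be the module of block diagonal $s\times s$-matrices. Consider the $P$-linear maps
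$$
\Theta\oplus\mathfrak{M}\stackrel{\alpha}{\longrightarrow}P^s\stackrel{\beta}{\longrightarrow}H=\bigoplus_{i\leq j}\bigl(P/(J_i+J_j)\bigr)^{s_{ij}}
$$
given by $\alpha(D,M)=Dg+Mg$ and $\beta(h)=(R_{ij}h)_{i\leq j}$. The kernel of $\beta$ consists of the first-order perturbations of $g$ to which the relations extend, and the image of $\alpha$ consists of the trivial perturbations.

For the rest of this section we assume the following:
\begin{itemize}
\item[$(*)$] \emph{At each $\fp\in U$ the ideals $J_0,\ldots,J_m$ are in coordinate position, and the quotient of $P$ by the sum of those $J_i$ that lie in $\fp$ is smooth at $\fp$.}
\end{itemize}

\begin{lemma}
\label{rigidity}
There is an integer $l\geq 0$ with $\fa^l\Ker(\beta)\subset\Image(\alpha)$.
\end{lemma}

\begin{proof}
It suffices to check $\Ker(\beta)_\fp\subset\Image(\alpha)_\fp$ for each $\fp\in U$. We work over $P_\fp$ and drop the localization from the notation. Choose a regular system of parameters $(a_l)$ such that each $J_i$ is the unit ideal or is generated by the $a_l$ with $l$ in some index set $L_i$. Put $L_i=\varnothing$ for the unit ideals, and $L=\bigcup L_i$. The smoothness in $(*)$ provides $D_l\in\Theta$ with $D_l(a_{l'})=\delta_{ll'}$ for $l,l'\in L$.

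Let $h\in\Ker(\beta)$. Then sending the entries of $g$ in the $i$-th and $j$-th block to the corresponding entries of $h$ defines a linear map $J_i+J_j\to P/(J_i+J_j)$. For $i=j$ we denote it by $\varphi_i:J_i\to P/J_i$. The existence of the maps for $i<j$ shows that
$$
\varphi_i(a_l)\equiv\varphi_j(a_l)\pmod{J_i+J_j}\qquad\text{for all $l\in L_i\cap L_j$}.
$$

The $J_i$ generate a distributive lattice of ideals. Indeed, this is true for monomial ideals in a polynomial ring over $\FF_p$, and the homomorphism sending the indeterminates to the $a_l$ is flat, so extension of ideals commutes with finite intersections. For ideals $K_1,\ldots,K_e$ in a distributive lattice, residue classes $f_i$ modulo $K_i$ that agree modulo all $K_i+K_j$ have a common representative. To see this, let $f$ represent the first $e-1$ classes. Then $f-f_e$ lies in $\bigcap_{i<e}(K_i+K_e)=(\bigcap_{i<e}K_i)+K_e$, so $f$ can be corrected by an element of $\bigcap_{i<e}K_i$.

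So for each $l\in L$ there is an element $f_l$ that represents $\varphi_i(a_l)$ for all $i$ with $l\in L_i$. Set $D=\sum f_lD_l$. The linear map $J_i\to P/J_i$ induced by $D$ equals $\varphi_i$: either the two maps agree on the generators $a_l$, or their target is zero. Thus the entries of $h-Dg$ in the $i$-th block lie in $J_i$. This means $h-Dg=Mg$ for some $M\in\mathfrak{M}$.
\end{proof}

\begin{proposition}
\label{determinacy}
There is an integer $N$ with the following property. Let $g'\in P^s$, and let $R'_{ij}$ be matrices of type $(i,j)$ such that
$$
R'_{ij}g'=0,\qquad g'\equiv g\quad\text{and}\quad R'_{ij}\equiv R_{ij}\pmod{\fa^N}.
$$
Write $J'_i$ for the ideal generated by the $i$-th block of $g'$. Then there is a $k$-automorphism $\psi$ of $P$, congruent to the identity modulo $\fa^2$, with $\psi(J'_i)=J_i$ for all $i$.
\end{proposition}

\begin{proof}
By the Artin--Rees Lemma and Lemma \ref{rigidity}, there is some $c\geq 1$ such that for all $l\geq 0$
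\begin{gather}
\label{first inclusion}
\beta^{-1}(\fa^{l+c}H)\subset\Ker(\beta)+\fa^lP^s,\\
\label{second inclusion}
\Ker(\beta)\cap\fa^{l+c}P^s\subset\fa^l\Image(\alpha).
\end{gather}
We claim that $N=2c+1$ works. Say that $(g',R'_{ij})$ has \emph{level $l$} if $R'_{ij}$ is of type $(i,j)$, and
$$
R'_{ij}g'=0,\qquad g'\equiv g\pmod{\fa^{l+c}},\qquad R'_{ij}\equiv R_{ij}\pmod{\fa^{c+1}}.
$$
The given datum has level $c+1$. We now explain how to pass from any level $l\geq c+1$ to level $l+1$.

Set $h=g'-g$. Then $R_{ij}h=(R_{ij}-R'_{ij})h-R'_{ij}g$. The first summand has entries in $\fa^{l+2c+1}$. The second has entries in $J_i+J_j$, because $R'_{ij}$ is of type $(i,j)$. By \eqref{first inclusion} we can write $h=h_1+h_2$ with $h_1\in\Ker(\beta)$ and $h_2\in\fa^{l+c+1}P^s$. Then $h_1\in\fa^{l+c}P^s$, so \eqref{second inclusion} gives
$$
h_1=Dg+Mg\qquad\text{with}\qquad D\in\fa^l\Theta,\quad M\in\fa^l\mathfrak{M}.
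$$
Let $\tau$ be the continuous $k$-algebra endomorphism of $P$ that sends each variable $z$ to $z-Dz$. We have $\tau(f)\equiv f-Df$ modulo $\fa^{2l}$ for all $f\in P$, because both sides define continuous $k$-algebra homomorphisms $P\to P/\fa^{2l}$ that agree on the variables. In particular $\tau$ is congruent to the identity modulo $\fa^l$. Put
$$
g''=(1-M)\,\tau(g')\qquad\text{and}\qquad R''_{ij}=\tau(R'_{ij})\,(1-M)^{-1}.
$$
Then $R''_{ij}g''=0$. The matrix $R''_{ij}$ is of type $(i,j)$ because $M$ is block diagonal, and it is congruent to $R'_{ij}$ modulo $\fa^l\subset\fa^{c+1}$. Since $Dh$ and $Mh$ have entries in $\fa^{2l}$, we get
$$
g''\equiv g'-Dg'-Mg'\equiv g+h-h_1=g+h_2\pmod{\fa^{2l}}.
$$
As $2l\geq l+c+1$, the new datum has level $l+1$.

Iterating, we obtain $\tau_l$ and $M_l$ for all $l\geq c+1$. Starting with the identity for $\psi_{c+1}$ and $G_{c+1}$, define
$$
\psi_{l+1}=\tau_l\circ\psi_l\qquad\text{and}\qquad G_{l+1}=(1-M_l)\,\tau_l(G_l).
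$$
The vector constructed at level $l$ is $G_l\,\psi_l(g')$. Consecutive terms of both sequences agree modulo $\fa^l$. So they converge to a $k$-algebra endomorphism $\psi$ and a block diagonal matrix $G$, with $G\,\psi(g')=g$. Both are congruent to the identity modulo $\fa^2$, and thus invertible. Hence $\psi(J'_i)=J_i$.
\end{proof}

\section{Constructions via cross-ratios}
\label{Examples}

We now prove Theorem \ref{examples}. The examples become singular along a curve after an inseparable extension, and there we use Whitney's device of transcendentally varying cross-ratios \cite{Whitney}.

Suppose $k$ is imperfect, and fix $t\in k\smallsetminus k^p$. Choose $e\in\{5,6\}$ prime to $p$, a power $q>e$ of $p$, and distinct scalars $c_1,\ldots,c_{e-1}\in k^p$ with $c_1=0$ and $c_2=1$. Let $\varphi\in z\FF_p[[z]]$ be transcendental over $\FF_p(z)$. Put
$$
\lambda_3=c_3+z,\qquad\lambda_4=c_4+\varphi,\qquad \lambda_i=c_i\quad(i\neq 3,4),
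$$
and consider the binary form
$$
G=y\prod_{i=1}^{e-1}(x-\lambda_iy)
$$
with coefficients in $k^p[[z]]$. The differences $\lambda_i-\lambda_j$, $i\neq j$ are units, and Euler's Formula expresses $G$ through $\partial_xG$ and $\partial_yG$. So every prime ideal that contains these two derivatives contains $x$ and $y$.

Set $k'=k(t^{1/q})$. The subfields $k'$ and $\FF_p((z))$ of $k'((z))$ are linearly disjoint over $\FF_p$, so $\lambda_3$ and $\lambda_4$ are algebraically independent over $k'$.

\begin{lemma}
\label{whitney}
The $k'$-algebra $A'=k'[[x,y,z,w]]/(w^q+G)$ is not the completion of the local ring at a closed point of a $k'$-scheme of finite type.
\end{lemma}

\begin{proof}
By the above remark on the derivatives of $G$, the singular locus of $A'$ is defined by the prime ideal $\fq=(x,y,w)$. Suppose $A'$ is the completion of such a local ring $R$, and let $\fp\subset R$ be the radical ideal defining the singular locus. Since $R$ is excellent, we have $\fp A'=\fq$. So $R/\fp$ is a one-dimensional domain with completion $k'[[z]]$. Its field of fractions $K$ has transcendence degree one over $k'$, and is a subfield of $L=k'((z))$. Using flatness and $q>e$, we get for the tangent cones
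$$
\gr(R_\fp)\otimes_KL=\gr(A'_\fq)=L[x,y,w]/(G).
$$
Thus the projectivized tangent cone of $R_\fp$ is a plane curve over $K$ that becomes a union of $e$ concurrent lines over $L$. These lines are already defined over the algebraic closure of $K$, so their cross-ratios are algebraic over $K$. But $\lambda_3$ and $\lambda_4$ are among the cross-ratios, which contradicts their algebraic independence over $k'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{examples}]
Take
$$
f_1=w^q-tz^q+G\qquad\text{and}\qquad f_2=w^q-t+G.
$$
Extend $t$ to a $p$-basis of $k$. Then $\partial_tG=0$, so $\partial_tf_2=-1$, and $A_2$ is regular. A singular prime of $A_1$ contains $\partial_tf_1=-z^q$, as well as $\partial_xG$ and $\partial_yG$. It therefore contains $z,x,y$, and then also $w$. So $A_1$ has regular punctured spectrum.

Over $k'$ we have $f_1=(w-t^{1/q}z)^q+G$ and $f_2=(w-t^{1/q})^q+G$. Hence both rings $A_i\otimes_kk'$ have $A'$ as their completion at a maximal ideal. If $A_i$ were $k$-isomorphic to a completion of an algebra $C$ of finite type, then $A'$ would be the completion of $C\otimes_kk'$ at a maximal ideal. This is excluded by Lemma \ref{whitney}.
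\end{proof}

\section{Proofs for the main results}
\label{Proofs}

We begin with the results on fields of representatives.

\begin{proof}[Proof of Theorem \ref{representatives}]
Extend $\iota_0$ to a presentation $\pi:P\to A$, and apply Proposition \ref{moving} to the ideals $J_i=\pi^{-1}(\fb_i)$. Then $\pi\circ\sigma$ is another presentation, and identifies $A/\fb_i$ with $P/\sigma^{-1}(J_i)$. Its restriction $\iota$ to $k$ has the required properties, because smoothness implies geometric regularity.
\end{proof}

\begin{proof}[Proof of Corollary \ref{geometrically normal}]
Apply the theorem with $I$ the maximal ideal and $\fb_1=0$. This takes care of the non-maximal primes. If $A$ itself is regular, it is a power series ring over each field of representatives, hence geometrically regular. The homomorphism $A\to A\otimes_kk'$ is finite and flat, so it preserves the dimension and depth of the local rings. Therefore $A\otimes_kk'$ inherits the conditions $(R_j)$ and $(S_j)$, and Serre's Criteria give the rest.
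\end{proof}

For the algebraization we use Artin approximation, in the form that follows from Popescu's Theorem (\cite{Popescu}, see \cite{SP}, Tag 0AH5). Let $P^h$ be the henselization of $k[z]$ along the ideal generated by the $x_i$. Then every solution in $P$ of a finite system of polynomial equations over $P^h$ is congruent, modulo any given power of $\fa$, to a solution in $P^h$. Recall that $P^h$ is the filtered colimit of the \'etale $k[z]$-algebras $Q$ with $Q/(x_1,\ldots,x_{n''})=k[y_1,\ldots,y_{n'}]$, and that each of these has completion $P$.

\begin{proof}[Proof of Theorem \ref{algebraization}]
Choose a presentation $\pi:P\to A$, and set $J_0=\Ker(\pi)$ and $J_i=\pi^{-1}(\fb_i)$ for $1\leq i\leq m$. These ideals are in coordinate position at each $\fp\in U$. Indeed, if $\fp$ does not contain $J_0$, they all become the unit ideal. Otherwise $J_0P_\fp$ is generated by part of a regular system of parameters, and we complete this by lifting the given parameters of $(P/J_0)_\fp$. In particular, the quotient of $P$ by any sum of some of the $J_i$ is regular at its points in $U$.

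Apply Proposition \ref{moving} to the finite collection of all these sums, and replace $\pi$ by $\pi\circ\sigma$. The quotients are now smooth at their points in $U$, so condition $(*)$ from Section \ref{Determinacy} holds. Choose $g$ and $R_{ij}$ as in that section, and $N$ as in Proposition \ref{determinacy}.

Regard $R_{ij}g=0$ as a system of polynomial equations, where the unknowns are the entries of $g$, and the entries of $R_{ij}$ in the columns of the $i$-th and $j$-th block. Approximation yields a solution $g',R'_{ij}$ in $P^h$ that is congruent to the given one modulo $\fa^N$. By Proposition \ref{determinacy}, there is a $k$-automorphism $\psi$ of $P$ with $\psi(J'_i)=J_i$ and $\psi(\fa)=\fa$.

The entries of $g'$ come from some \'etale algebra $Q$ as above. Let $C$ be the quotient of $Q$ by the entries of the zeroth block, $\fc_i\subset C$ the ideal generated by the $i$-th block, and $\fc$ the ideal generated by $x_1,\ldots,x_{n''}$. Then $\widehat{C}=P/J'_0$, and $\pi\circ\psi$ induces an isomorphism $\widehat{C}\to A$ with property (1).

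It remains to arrange (2). Let $C'$ be the quotient of $C$ by a sum of some of the $\fc_i$, possibly the empty sum. Its completion is $k$-isomorphic to the quotient of $P$ by a sum of some of the $J_i$, hence geometrically regular at all primes not containing $\fc$. The completion is faithfully flat over $(1+\fc)^{-1}C'$. So $C'$ is geometrically regular, and thus smooth, at those primes of this localization that do not contain $\fc$. This means that $\fc C'$ lies in the radical ideal of the non-smooth locus after localizing at $1+\fc$, and hence already after inverting a single element of $1+\fc$. Inverting such elements for the finitely many $C'$ does not change $\widehat{C}$, and gives (2).
\end{proof}

The last proof is Temkin's argument from \cite{Temkin 2008}, Sections 2.3 and 3.4, with Theorem \ref{algebraization} in place of Elkik's Theorem. We include it in order to keep track of dimensions. It uses the following standard facts. For a quasi-excellent ring, the homomorphism to the completion along any ideal is regular (\cite{SP}, Tag 0AH2). A composition of blowing-ups of a noetherian scheme with centers over a closed set $S$ is a blowing-up with center supported in $S$ (\cite{SP}, Tag 080B). Blowing-ups commute with flat base-change, preserve reducedness, and do not increase the dimension.

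\begin{proof}[Proof of Theorem \ref{desingularization}]
Let $X$ be a reduced noetherian quasi-excellent $\FF_p$-scheme of dimension at most $d$. \emph{Suppose first that the reduced closed subscheme $S=\Sing(X)$ is of finite type over a field $k$.} Let $X'\to X$ be a blowing-up with center supported in $S$, and $V=\Spec(R)$ be an affine open set meeting $S$. We claim that there is a blowing-up $X''\to X'$, with center supported in $\Sing(X')$, such that $X''$ is regular over $V$. This does not alter $X'$ where it is already regular. So applying the claim successively to finitely many open sets covering $S$ will produce a desingularization.

Let $(A,I)$ be the completion of $R$ along $S\cap V$. This is an adic pair over $k$. It is regular outside $V(I)$ because $R\to A$ is regular. Choose $C$ and $\fc$ as in Theorem \ref{algebraization}. An irreducible component of $\Spec(C)$ that is disjoint from $V(\fc)$ lies in the smooth locus, hence is a connected component, and we discard it. The local rings at the points of $V(\fc)$ have the same completions as the corresponding local rings of $X$, and these completions are reduced. It follows that $C$ is reduced, of dimension at most $d$.

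Over $V$, the center of $X'\to X$ is a closed subscheme of $\Spec(A/I^l)=\Spec(C/\fc^l)$ for some $l$. Let $Y$ be the blowing-up of $\Spec(C)$ with this center, and $X'_V\subset X'$ the preimage of $V$. By flatness we have
\begin{equation}
\label{common base-change}
X'_V\otimes_RA=Y\otimes_CA.
\end{equation}
So the preimage of $S$ in $X'_V$ and the preimage of $V(\fc)$ in $Y$ have the same infinitesimal neighborhoods. Corresponding points have isomorphic complete local rings, and both schemes are regular outside these preimages. Thus the singular loci correspond to each other.

By assumption, $Y$ has a desingularization. Its center $Z$ lies in one of the infinitesimal neighborhoods, and can be viewed as a closed subscheme of $X'_V$ supported in the singular locus. Let $X''\to X'$ be the blowing-up along the schematic closure of $Z$, which is supported in the closed set $\Sing(X')$. Then \eqref{common base-change} also holds for $X''_V$ and the desingularization of $Y$. Comparing complete local rings again, we see that $X''$ is regular over $V$. This proves the claim.

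\emph{Now let $X$ be arbitrary.} Among all blowing-ups $f:X'\to X$ with center supported in $\Sing(X)$, choose one for which the closed set $T=f(\Sing(X'))$ is minimal. Suppose $T$ is non-empty, and let $\eta$ be one of its generic points. The singular locus of $X'\times_X\Spec(\shO_{X,\eta})$ lies in the closed fiber, hence is of finite type over $\kappa(\eta)$. By the first part, this scheme has a desingularization. The schematic closure of its center in $X'$ is supported in $\Sing(X')$. Blowing it up, we obtain a scheme whose singular locus maps into $T\smallsetminus\{\eta\}$. This contradicts minimality, so $X'$ is regular.
\end{proof}

\end{document}
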